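\documentclass[10pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\X}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\w}{\mathbf w}
\newcommand{\LL}{\mathbf L}
\newcommand{\J}{\mathbf J}
\newcommand{\T}{\mathbf T}
\newcommand{\G}{\mathbf G}
\newcommand{\D}{\mathbf D}
\newcommand{\Err}{\mathrm{Err}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}
\title[Asymptotics of solitary water waves]{On asymptotic stability of solitary water waves\\ with strong surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
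We study the two-dimensional irrotational Euler equations with a free surface and a flat bottom, at Bond number larger than $1/3$. Long waves in this regime are modeled by the Good Boussinesq equation. Amick and Kirchg\"assner constructed small solitary waves in 1989, and Mielke proved their conditional orbital stability in 2002. We prove that these waves are asymptotically stable in the energy space, subject only to the existence of the solution. Every regular solution that starts close to such a wave in energy satisfies an integrated local energy decay estimate on its whole lifespan. If it is global, it converges to a nearby solitary wave in a subsonic cone. No weights or symmetry are required, and no bound is assumed on the slope, the curvature or any higher norm. The proof rests on a virial estimate that remains coercive on arbitrarily steep surfaces, and on the absence of embedded eigenvalues, which we also establish.
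\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}
Consider an ideal irrotational fluid in $\Omega_\eta=\{(x,z):-1<z<\eta(x)\}$. Depth, density and gravity equal one, and $\beta$ is the surface tension, or Bond number. Let $u$ be the $x$-derivative of the surface trace of the velocity potential. The velocity is $(\chi_z,-\chi_x)$, where the stream function $\chi=\chi[\eta]u\in H^1(\Omega_\eta)$ vanishes on the bottom and satisfies
\begin{equation}\label{weak}
\int_{\Omega_\eta}\nabla\chi\cdot\nabla F=\int u\,F(x,\eta)\qquad\text{for all }F\in H^1(\Omega_\eta)\text{ with }F(\cdot,-1)=0 .
\end{equation}
Integrals without a domain are over $\R$. Put $s(p)=\sqrt{1+p^2}-1$ and
\[
K[\eta]u=\chi|_{z=\eta},\qquad \B[\eta,u]=\big(\tfrac12(\chi_z^2-\chi_x^2)-\eta_x\chi_x\chi_z\big)\big|_{z=\eta}.
\]
The water wave equations in Zakharov's form (see \cite{Lan}) are
\begin{equation}\label{WW}
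\begin{cases}
\partial_t\eta+\partial_xK[\eta]u=0,\\
\partial_tu+\partial_x\big(\eta-\beta\,\partial_xs'(\eta_x)+\B[\eta,u]\big)=0 .
\end{cases}
\end{equation}
We call a solution \emph{regular} on $[0,T)$ if it belongs to $C^1([0,T);H^4\times H^4)$ and $\inf_x\eta(t,x)>-1$ for each $t$. This assumption only serves to justify integrations by parts. For the local Cauchy theory see \cite{ABZ,Lan}. Regular solutions conserve
\[
H=\frac12\int_{\Omega_\eta}|\nabla\chi|^2+\int\Big(\frac12\eta^2+\beta s(\eta_x)\Big)\quad\text{(Energy)},\qquad P=\int\eta u\quad\text{(Momentum)}.
\]

Throughout, $\beta_0:=\beta-\frac13>0$. Linear waves have squared frequency
\[
(1+\beta k^2)k\tanh k=k^2+\beta_0k^4+O(k^6),
\]
so the two-way long wave model for \eqref{WW} is the Good Boussinesq (GB) equation. Like GB, system \eqref{WW} has subsonic solitary waves $(\eta_c,u_c)(x-ct)$. For $c$ slightly below $1$ they were found by Amick and Kirchg\"assner \cite{AK} (see also Sachs \cite{Sac}), and
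\begin{equation}\label{Q}
\eta_c(x)\approx\ep^2Q(\ep x),\qquad \ep=\sqrt{1-c^2},\qquad Q(X)=-\sech^2\Big(\frac X{2\sqrt{\beta_0}}\Big).
\end{equation}
Mielke \cite{Mie} proved that they are orbitally stable as long as the solution exists and a stronger norm of the surface stays bounded. Buffoni \cite{Buf} obtained a result of the same kind by minimization. These theorems do not say whether the perturbation leaves the wave.

That question has been answered for several models. For KdV it goes back to Pego and Weinstein \cite{PW} and to Martel and Merle \cite{MM}; for the Benney--Luke equation see \cite{MPQ}. Maul\'en and Mu\~noz \cite{MaMu1} proved asymptotic stability in the energy space for GB, in a range of speeds, as the first step of a program on two-way shallow water systems. Bae, Cuccagna, Del Santo and Maeda \cite{BCDM} reached all stable GB speeds, and the integrable Kaup--Broer--Kupershmidt system is treated in \cite{MaMu2}. For the quasilinear Euler--Poisson system, convergence is proved in \cite{BCM} for solutions assumed to stay close to the wave in a norm stronger than the energy. For the water wave equations themselves, the closest result we know is the \emph{linear} asymptotic stability of small pure gravity waves, due to Pego and Sun \cite{PS}. Here we prove nonlinear asymptotic stability for \eqref{WW}.

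We measure perturbations by their physical energy. The potential $\Phi_c$ and the stream function $\Psi_c$ of the solitary wave extend harmonically to $|z|\le1$ (Lemma \ref{sol}). Given a state $(\eta,u)$ with $\eta\le1$ and parameters $(c,\rho)$, set $y=x-\rho$ and
\begin{equation}\label{pert}
w(y)=\eta(y+\rho)-\eta_c(y),\qquad \chi(y,z)=(\chi[\eta]u)(y+\rho,z)-\Psi_c(y,z),\qquad \Omega=\Omega_{\eta_c+w}.
\end{equation}
From now on, $\chi$ without arguments denotes this difference. For a weight $\omega(y)$ let
\[
\E_\omega=\int_\Omega\omega^2|\nabla\chi|^2+\int\omega^2\big(w^2+s(w_y)\big).
\]
We call $\E=\E_1$ the \emph{relative energy}, and we write $e(x_0)$ for the part of it located in $|x-x_0|\le1$. For surfaces of bounded slope that stay away from the bottom, $\E^{1/2}$ is comparable to the distance to the wave in $H^1\times H^{-1/2}$.

\begin{thm}\label{MT}
Let $\beta>\frac13$. There is $c_*\in(0,1)$ such that, whenever $c_*<c_0<\sigma<1$, there are $C_0,\delta_0>0$ with the following property. Let $(\eta,u)$ be a regular solution of \eqref{WW} on $[0,T)$, $0<T\le\infty$, whose initial relative energy with respect to $(c_0,0)$ is at most $\delta^2\le\delta_0^2$. Then there are $C^1$ parameters $c(t),\rho(t)$, relative to which:
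\begin{enumerate}
\item[$(i)$] $\E(t)+|c(t)-c_0|^2+|\rho'(t)-c(t)|^2\le C_0\delta^2$ on $[0,T)$.
\item[$(ii)$] For every Lipschitz path $x_*$ with $|x_*'|\le\sigma$, in particular for $x_*=\rho+\text{const}$,
\begin{equation}\label{LED}
\int_0^T\Big(e(t,x_*(t))+|\rho'-c|^2+|c'|\Big)dt\le C_0\delta^2 .
\end{equation}
\item[$(iii)$] If $T=\infty$, then $c(t)$ and $\rho'(t)$ have a common limit $c_+$. For every $1\le q<\infty$,
\begin{equation}\label{AS}
\lim_{t\to\infty}\ \sup_{|x_0|\le\sigma t}\big\|(\eta,u)(t)-(\eta_{c_+},u_{c_+})(\cdot-\rho(t))\big\|_{(L^q\times H^{-2})(x_0-1,x_0+1)}=0 .
\end{equation}
\end{enumerate}
\end{thm}

The constants depend only on $\beta$, $c_0$ and $\sigma$. The initial surface may be arbitrarily steep, and the higher norms of the solution may grow at any rate, or blow up at $T$.

The topology in \eqref{AS} allows for thin spikes and fast ripples at exceptional times. Outside a set of times of finite measure, \eqref{LED} gives convergence in the full energy on any fixed window around the wave, and hence uniform convergence of the surface there. If the solution happens to be bounded in $H^4\times H^4$, interpolation improves \eqref{AS} to $H^3\times H^3$.

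The theorem does not assert global existence. As far as we know, this is open for general smooth data near a solitary wave. Parts $(i)$ and $(ii)$ do not need it. Nontrivial global solutions covered by $(iii)$ are the two-soliton solutions of Ming, Rousset and Tzvetkov \cite{MRT}, at large times and with a very small second wave. They also show that \eqref{AS} cannot hold on the whole line, and that $\delta_0$ must depend on $\sigma$. We do not treat solitary waves of large amplitude, or surfaces that overturn.

\subsection{Main difficulties}
As in \cite{MaMu1,BCDM}, we first prove a virial estimate with a localized error, and then remove this error. Both steps must be carried out with the energy alone.

\medskip\noindent
{\it A corrected momentum.} A localized momentum is the natural monotone quantity for subsonic waves \cite{BGS,MaMu1}. For \eqref{WW}, the flux of $\eta u$ does not control the kinetic energy of short waves. We add a correction that equalizes the kinetic and potential parts of the flux at each frequency. The new flux is positive in every subsonic frame. Corrected momentum densities were used by Alazard, Ifrim and Tataru \cite{AIT1,AIT2} to prove Morawetz inequalities near the rest state, for zero or weak surface tension and under uniform Sobolev bounds.

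\medskip\noindent
{\it Steep surfaces.} The energy does not control $\eta_x$ in $L^\infty$, or even in $L^2$, so $K[\eta]$ cannot be expanded. We cut the fluid along a Lipschitz envelope of the surface. The part below is almost linear. The caps above are not, but exact Rellich identities, of the kind used in \cite{BO,AZ}, compute their flux. The high frequency limit $\frac34$ of the correction, which the linear theory dictates, turns out to make this flux positive too.

\medskip\noindent
{\it Embedded eigenvalues.} The virial estimate is sharp in $\ep$. It therefore gives compactness of eigenfunctions in the KdV scaling, and reduces their absence to the same fact for KdV. A reduction to KdV, by other means, is also the basis of \cite{PS}.

\medskip\noindent
{\it Loss of derivatives.} In \cite{BCDM,BCM} the localized error is removed by Kato smoothing, proved with Jost functions. We use instead a compactness argument in the spirit of Mourre \cite{Mou}. It needs the equation only in $H^{-3}$, where all nonlinear terms are controlled by the energy.

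\subsection{Organization of this work}
Section \ref{S2} contains the decomposition of the solution and orbital stability. Section \ref{S3} proves the virial estimates. Section \ref{S4} excludes embedded eigenvalues, and Section \ref{S5} controls the localized error. Theorem \ref{MT} is proved in Section \ref{S6}. The appendices contain the construction of the waves and the exact identities.

\section{Linearization, modulation and orbital stability}\label{S2}

Fix $c_0$ with $\ep=\sqrt{1-c_0^2}$ small. All speeds $c$ satisfy $|c-c_0|\le\ep^3$. Constants in $\lesssim$ and $\simeq$ depend only on $\beta$ and on orders of differentiation. Those in $\lesssim_\ep$ may also depend on $\ep$. We write $\|\cdot\|$ for $L^2$ norms, $D=-i\partial_y$ and $\X=H^1\times H^{-1/2}$. Note that $s(p)\simeq\min(p^2,|p|)$.

\subsection{Rewriting of the problem}
The next lemma is proved in Appendix \ref{AppA}.

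\begin{lem}\label{sol}
There is $\kappa>0$ such that the following holds for $\ep$ small, with $\mu(y)=\sech(\kappa\ep y)$. There are an even function $\eta_c$ and a bounded holomorphic function $\Phi_c+i\Psi_c$ of $y+iz$, $|z|\le1$, with $\Psi_c$ even in $y$, such that
\begin{equation}\label{steady}
\Psi_c(y,-1)=0,\qquad\Psi_c(y,\eta_c)=c\eta_c,\qquad\eta_c+\Pi_c(y,\eta_c)=\beta\,\partial_ys'(\eta_c'),
\end{equation}
where $\Pi_c=\frac12|\nabla\Psi_c|^2-c\,\partial_z\Psi_c$. Moreover
\begin{equation}\label{decay}
|\partial_y^j\eta_c|+|\partial_y^j\partial_z^l\Psi_c|\lesssim\ep^{2+j}\mu^4,\qquad j,l\ge0,
\end{equation}
and $\ep^{-2}\eta_c(\cdot/\ep)\to Q$ in every $H^j$ as $\ep\to0$. The dependence on $c$ is smooth, and the $c$-derivatives obey \eqref{decay} with $\lesssim_\ep$.
\end{lem}

The solitary wave is $(\eta_c,u_c)$ with $u_c=\partial_y[\Phi_c(y,\eta_c)]$. In the variable $y$ we write $\eta=\eta_c+w$. We complete \eqref{pert} by
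\[
v=u-\partial_y[\Phi_c(y,\eta)],\qquad \w=(w,v),\qquad\theta=K[\eta]v,\qquad\B=\B[\eta,v].
\]
Then $\chi=\chi[\eta]v$. Define
\begin{gather*}
a(y,w)=\Psi_c(y,\eta_c+w)-\Psi_c(y,\eta_c),\qquad b(y,w)=\Pi_c(y,\eta_c+w)-\Pi_c(y,\eta_c),\\
S(y,p)=s(\eta_c'+p)-s(\eta_c')-s'(\eta_c')p .
\end{gather*}
Subscripts $y,w,p$ on these three functions are partial derivatives, whereas $\partial_y$ is the total derivative. We evaluate $S$ at $p=w_y$, and put $a_0=a_w(y,0)$, $b_0=b_w(y,0)$. Since $\partial_z^2\Psi_c=-\partial_y^2\Psi_c$ and $c\eta_c=\int_{-1}^{\eta_c}\partial_z\Psi_c\,dz$, estimate \eqref{decay} gives
\begin{equation}\label{ab}
|b_w|\lesssim\ep^4\mu^4,\qquad|\partial_y^j(a_0-\eta_c)|\lesssim\ep^{4+j}\mu^4 .
\end{equation}
Since $s''$ and $s'''$ are bounded,
\begin{equation}\label{SS}
|S_p-s'(p)|\lesssim|\eta_c'|\min(|p|,1),\qquad|S-s(p)|\lesssim|\eta_c'|s(p),\qquad|S_y|\lesssim|\eta_c''|s(p).
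\end{equation}

Let $P_c$ and $d(c)$ be the values of $P$ and $H-cP$ at the solitary wave. The following exact identities are proved in Appendix \ref{AppB}.

\begin{lem}\label{ident}
For a regular solution with $\eta\le1$ and $C^1$ parameters $c(t),\rho(t)$,
\begin{equation}\label{sys}
\begin{cases}
\partial_tw=\rho'w_y-\partial_y(\theta+a)+m_1,\\
\partial_tv=\rho'v_y-\partial_y\big(w-\beta\,\partial_yS_p+\B+a_wv+b\big)+m_2,
\end{cases}
\end{equation}
where
\[
m_1=(\rho'-c)\eta_c'-c'\partial_c\eta_c,\qquad m_2=\partial_y\big[(\rho'-c)a_w-c'(\partial_c\Phi_c)(y,\eta)\big].
\]
Moreover,
\begin{gather}
P=P_c+\int(a+\eta_cv)+\int wv,\label{P}\\
H-cP-d(c)=\mathcal H:=\frac12\int_\Omega|\nabla\chi|^2+\int(a-cw)v+\int\Big(\frac{w^2}2+\int_0^wb(y,\tau)d\tau+\beta S\Big).\label{H}
\end{gather}
Finally, let $\Xi=\frac12(\chi_z^2-\chi_y^2)$. If $\varphi(y)$ and $Z(y,z)$ are bounded and Lipschitz, with $Z(\cdot,-1)=0$, then
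\begin{equation}\label{Rel}
\int\varphi\,(\eta_y\B-v\theta_y)=\int_\Omega\varphi'\,\Xi,\qquad\int Z(y,\eta)\,\B=\int_\Omega\big(Z_z\Xi+Z_y\chi_y\chi_z\big).
\end{equation}
\end{lem}

The linearization of \eqref{sys} is $\partial_t\w=-\J\partial_y\LL\w+(\rho'-c)\T-c'\D$, where
\begin{gather*}
\J=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\LL=\begin{pmatrix}1+b_0-\beta\,\partial_y\,s''(\eta_c')\,\partial_y&a_0-c\\a_0-c&K[\eta_c]\end{pmatrix},\\
\T=(\eta_c',a_0'),\qquad\D=\big(\partial_c\eta_c,\ \partial_y[(\partial_c\Phi_c)(y,\eta_c)]\big).
\end{gather*}
Put $\G=(a_0,\eta_c)$, so that $\J\partial_y\G=\T$. Apply \eqref{sys} and \eqref{P}, with $c$ fixed and $\rho=ct$, to the neighboring solitary waves, and differentiate in their position and speed. This gives
\begin{equation}\label{ker}
\LL\T=0,\qquad\LL\D=\G,\qquad\partial_cP_c=\ip\D\G .
\end{equation}
By \eqref{H} the wave is a critical point of $H-cP$, so $d'(c)=-P_c$. Note that $\T$ is odd, while $\D$ and $\G$ are even.

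\subsection{Technical estimates}
A weight is \emph{admissible} if $\omega=\sech((y-y_0)/A)$ with $y_0\in\R$ and $A_0\le A\le\infty$, where $A_0(\beta)$ is large. In particular $1$ and $\mu$ are admissible. Let $m(k)$ be holomorphic and $O((1+|k|)^j)$ in a fixed strip around $\R$. The identity
\[
\omega\,m(D)\,\omega^{-1}=\frac12\sum_\pm\Big(1\pm\tanh\frac{y-y_0}A\Big)m\Big(D\mp\frac iA\Big)
\]
shows that
\begin{equation}\label{comm}
\|\omega\,m(D)f-m(D)(\omega f)\|_{H^{l-j}}\lesssim A^{-1}\|\omega f\|_{H^l}.
\end{equation}

Let $\|h\|_{W^{1,\infty}}\le\frac12$ and $f\in H^{-1/2}$. We denote by $\chi_h(f)$ the pull-back of $\chi[h]f$ to $\Omega_0$ under $(y,z)\mapsto(y,h+(1+h)z)$. Then \eqref{weak} reads
\begin{equation}\label{flat}
\int_{\Omega_0}M_h\nabla\chi_h(f)\cdot\nabla F=\int fF(\cdot,0),\qquad
M_h=\begin{pmatrix}1+h&-(1+z)h'\\-(1+z)h'&\frac{1+(1+z)^2h'^2}{1+h}\end{pmatrix}.
\end{equation}
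For $h=0$,
\begin{equation}\label{chi0}
\chi_0(f)=\frac{\sinh((1+z)D)}{D\cosh D}f,\qquad K[0]=\mathsf t(D),\qquad\mathsf t(k):=\frac{\tanh k}k .
\end{equation}

\begin{lem}\label{ell}
For admissible $\omega$ and $h,h_1$ as above,
\begin{align*}
\|\omega\nabla\chi_h(f)\|&\simeq\|\omega f\|_{H^{-1/2}},\\
\|\omega\nabla(\chi_h(f)-\chi_{h_1}(f))\|&\lesssim\big\|(|h-h_1|+|h'-h_1'|)\,\omega\nabla\chi_h(f)\big\|,\\
\|\omega\chi_0(f)-\chi_0(\omega f)\|_{H^1(\Omega_0)}&\lesssim A^{-1}\|\omega f\|_{H^{-1/2}} .
\end{align*}
\end{lem}
\begin{proof}
If $F$ vanishes on the bottom, then $\|\omega F\|\le\|\omega F_z\|$. Hence every term in which a derivative falls on $\omega$ has relative size $A^{-1}$. For the first estimate take $F=\omega^2\chi_h(f)$ in \eqref{flat}, and then $F=\omega F_1$ with $F_1$ an extension of an arbitrary $H^{1/2}$ function. For the second, subtract the two equations and take $F=\omega^2(\chi_h(f)-\chi_{h_1}(f))$. For the third, use
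\[
\int_{\Omega_0}\nabla\chi_0(f)\cdot\nabla(\omega F)=\int_{\Omega_0}\nabla\chi_0(\omega f)\cdot\nabla F
\]
with $F=\omega\chi_0(f)-\chi_0(\omega f)$.
\end{proof}

\subsection{The linear part of a perturbation}\label{rough}
In this subsection $\w$ is a regular state with $\E\le\delta^2$, $\delta$ is small, and $\omega$ is admissible. Using $w^2\le2\int|ww_y|$ and splitting at $|w_y|=1$, we get
\begin{equation}\label{b1}
\|w\|_{L^\infty}\lesssim\delta,\qquad\int\omega^2|ww_y|\lesssim\E_\omega,\qquad\int\omega\,s(w_y)\le\delta\E_\omega^{1/2}.
\end{equation}
The last bound is Cauchy--Schwarz. Fix a smooth function $\varrho(z)$ with $\varrho(-1)=0$ and $\varrho=1$ for $z\ge-\frac12$. We use $\varrho F$ in \eqref{weak}, the formula $\theta=\int_{-1}^\eta\chi_z\,dz$, and $Z=\varrho(z)f(y)$ in \eqref{Rel}. This yields, whatever the slope,
\begin{gather}
\Big|\int F(y,\eta)v\Big|\lesssim\E_\omega^{1/2}\|F/\omega\|_{H^1(\Omega)},\qquad\|\omega v\|_{H^{-1}}+\|\omega\theta\|\lesssim\E_\omega^{1/2},\label{b2}\\
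\Big|\int f\B\Big|\lesssim\int_\Omega(|f|+|f'|)|\nabla\chi|^2 .\label{b3}
\end{gather}

Set $\ell=\delta^{1/2}$. Define the lower Lipschitz envelope of $w$, the fluid below it, and the caps:
\[
\tilde w(y)=\inf_{y'}\big(w(y')+\ell|y-y'|\big),\qquad\tilde\eta=\eta_c+\tilde w,\qquad\tilde\Omega=\Omega_{\tilde\eta},\qquad\mathcal C=\Omega\setminus\tilde\Omega .
\]
Then $|\tilde w_y|\le\ell$ and $\inf w\le\tilde w\le w$. Since $\chi$ is harmonic in the Lipschitz domain $\tilde\Omega$, there is a unique $v^\flat\in H^{-1/2}$ with $\chi|_{\tilde\Omega}=\chi[\tilde\eta]v^\flat$. Put
\begin{gather*}
w^\flat=w-(1+\partial_y)^{-1}\big(w_y\mathbf 1_{|w_y|>\ell}\big),\qquad\w^\flat=(w^\flat,v^\flat),\\
\mathcal R_\omega=\int_{\mathcal C}\omega^2|\nabla\chi|^2+\int_{|w_y|>\ell}\omega^2s(w_y).
\end{gather*}

\begin{lem}\label{lin}
The following hold.
\begin{enumerate}
\item[$(i)$] Each of the norms
\[
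\|\omega(w-w^\flat)\|,\quad\|\omega(w^\flat_y-w_y\mathbf 1_{|w_y|\le\ell})\|,\quad\|\omega(v-v^\flat)\|_{H^{-1}},\quad\|\omega(\theta-K[\eta_c]v^\flat)\|
\]
is $\lesssim\delta^{1/2}\E_\omega^{1/2}$.
\item[$(ii)$] $\E_\omega\simeq\|\omega\w^\flat\|_\X^2+\mathcal R_\omega$.
\item[$(iii)$] If $g(y,0)=0$ and $|g_w|+|g_{yw}|\lesssim\omega^2$ for $|w|\le\frac12$, then $|\int g(y,w)v|\lesssim\E_\omega$. If in addition $|g_{ww}|+|g_{yww}|\lesssim\omega^2$, then
\[
\int g(y,w)v=\int g_w(y,0)\,w^\flat v^\flat+O(\delta^{1/4}\E_\omega).
\]
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{b1}, $\int_{|w_y|>\ell}\omega|w_y|\lesssim\ell^{-1}\delta\E_\omega^{1/2}$. Young's inequality gives the first bound in $(i)$. The second follows from $w_y^\flat=w_y\mathbf 1_{|w_y|\le\ell}+(w-w^\flat)$. Next, \eqref{weak} on $\Omega$ and on $\tilde\Omega$ gives
\begin{equation}\label{cap}
\int F(y,\eta)v-\int F(y,\tilde\eta)v^\flat=\int_{\mathcal C}\nabla\chi\cdot\nabla F .
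\end{equation}
The caps have height $O(\delta)$, so the choice $F=f(y)$ proves the third bound. For the same reason $\|\omega(\theta-K[\tilde\eta]v^\flat)\|\lesssim\delta^{1/2}\E_\omega^{1/2}$. Lemma \ref{ell} lets us replace $\tilde\eta$ by $\eta_c$ at the cost $\ell\E_\omega^{1/2}$. This proves $(i)$, and $(ii)$ follows from $(i)$ and Lemma \ref{ell}.

We turn to $(iii)$. The infimum defining $\tilde w(y)$ is attained within distance $2\|w\|_{L^\infty}/\ell$, at a point where $\tilde w=w$. Hence $\{\tilde w<w\}$ is a union of disjoint bounded intervals $I=(y_1,y_2)$, on each of which
\[
\tilde w(y)=\min\big(w(y_1)+\ell(y-y_1),\ w(y_2)+\ell(y_2-y)\big).
\]
The graph of $w$ passes above the apex of this tent, so $\int_I|w_y|\ge\ell|I|$. Let $s_I=\int_Is(w_y)$. Since $\int_I|w_y|\le\frac\ell2|I|+C\ell^{-1}s_I$, we obtain
\[
\ell|I|+\sup_I(w-\tilde w)\le2\int_I|w_y|\lesssim\ell^{-1}s_I .
\]
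In particular $|I|\lesssim\delta$, so $\omega$ is comparable to a constant on $I$. Also $\int_I\tilde w_y^2=\ell^2|I|\lesssim s_I$, and $\tilde w_y=w_y$ almost everywhere outside these intervals. Summing over $I$,
\begin{equation}\label{area}
\int_{\mathcal C}\omega^2=\int\omega^2(w-\tilde w)\lesssim\delta^{1/2}\E_\omega,\qquad\|\omega\tilde w\|_{H^1}^2\lesssim\E_\omega .
\end{equation}
Take $F=g(y,\max(z-\eta_c,\tilde w))$ in \eqref{cap}. On $\mathcal C$ we have $|\nabla F|\lesssim\omega^2$. Thus
\[
\int g(y,w)v=\int g(y,\tilde w)v^\flat+O(\delta^{1/4}\E_\omega).
\]
The first claim follows, because $\|g(\cdot,\tilde w)/\omega\|_{H^1}\lesssim\|\omega\tilde w\|_{H^1}$. Under the additional hypothesis we may replace $g(y,\tilde w)$ by $g_w(y,0)\tilde w$, with error $O(\delta\E_\omega)$. Finally, by $(i)$ and \eqref{area}, $\omega(\tilde w-w^\flat)$ is $O(\delta^{1/2}\E_\omega^{1/2})$ in $L^2$ and $O(\E_\omega^{1/2})$ in $H^1$. It is therefore $O(\delta^{1/4}\E_\omega^{1/2})$ in $H^{1/2}$.
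\end{proof}

\subsection{The KdV limit and coercivity}
Let $\mathsf p(k)=1+\beta k^2$. For $|\alpha|<1$ define, with the unitary Fourier transform,
\begin{align*}
\|\w\|_\alpha^2&:=\int\big(\mathsf p|\hat w|^2-2\alpha\operatorname{Re}\hat w\bar{\hat v}+\mathsf t|\hat v|^2\big)\\
&\phantom{:}=\int\Big(\mathsf p-\frac{\alpha^2}{\mathsf t}\Big)|\hat w|^2+\int\mathsf t\,\Big|\hat v-\frac\alpha{\mathsf t}\hat w\Big|^2 .
\end{align*}
Since $0\le1/\mathsf t-1\le\min(|k|,k^2/3)$, uniformly in $\alpha$ we have
\begin{equation}\label{norm}
\begin{gathered}
\|\w\|_\alpha^2\ge(1-\alpha^2)\|w\|^2+\beta_0\|w_y\|^2,\\
\|\w\|_\alpha^2\simeq(1-\alpha^2)\|w\|^2+\|w_y\|^2+\|v-\alpha w\|_{H^{-1/2}}^2\gtrsim(1-\alpha^2)\|\w\|_\X^2 .
\end{gathered}
\end{equation}
Let $\LL^0$ be the operator of the form $\|\cdot\|_c^2$.

\begin{lem}\label{KdV}
If $\|\w_1\|_c,\|\w_2\|_c\le1$, then
\[
\ip{\LL\w_1}{\w_2}=\ip{\LL^0\w_1}{\w_2}+3\int\eta_cw_1w_2+O(\ep).
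\]
In particular $|\ip{\LL\w_1}{\w_2}|\lesssim1$.
\end{lem}
\begin{proof}
By Lemma \ref{ell}, the form $\LL-\LL^0$ has norm $O(\ep^2)$ on $\X$. By \eqref{norm}, $\|\w_j\|_\X\lesssim\ep^{-1}$ and $\|v_j-w_j\|_{H^{-1/2}}\lesssim1$. So we may replace $v_j$ by $w_j$ in this form, with error $O(\ep)$. By \eqref{ab}, the local terms then give $2\int\eta_cw_1w_2+O(\ep)$. By \eqref{flat},
\[
\int w_2\,(K[\eta_c]-K[0])w_1=\int_{\Omega_0}(\mathrm{Id}-M_{\eta_c})\nabla\chi_{\eta_c}(w_1)\cdot\nabla\chi_0(w_2).
\]
By \eqref{chi0} and Lemma \ref{ell}, the two gradients equal $(0,w_1)$ and $(0,w_2)$ up to $O(1)$ in $L^2$. The last entry of $\mathrm{Id}-M_{\eta_c}$ is $\eta_c+O(\ep^4)$, and the other entries are $O(\ep^2)$. The integral is thus $\int\eta_cw_1w_2+O(\ep)$.
\end{proof}

We need two classical facts about $\mathcal L=-\beta_0\partial_X^2+1+3Q$.
\begin{itemize}
\item[(K1)] $\ip{\mathcal Lf}f>0$ for every nonzero $f\in H^1$ orthogonal to $Q$ and $Q'$ \cite{Wei}.
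\item[(K2)] $\partial_X\mathcal L$ has no nonzero imaginary eigenvalue in $L^2$ \cite{PW}.
\end{itemize}
The second can be checked directly. After scaling, the operator is $\partial_x(-\partial_x^2+4-12\sech^2x)$, and it multiplies $f_\xi=\partial_x[e^{\xi x}(\xi-2\tanh x)^2]$ by $4\xi-\xi^3$. For a nonzero imaginary value of $4\xi-\xi^3$, the three roots have negative, zero and positive real part, and differ from $0$ and $\pm2$. Since $f_\xi\sim\xi(\xi\mp2)^2e^{\xi x}$ at $\pm\infty$, no nontrivial combination lies in $L^2$.

Suppose now that $\ep\to0$ along a sequence, with $c=c_0$, and that $\w=\w_\ep$ satisfies
\begin{equation}\label{seq}
\|\w\|_c=1,\qquad\ip\w\G=\ip\w\T=0 .
\end{equation}
Set $(W_\ep,V_\ep)(X)=\ep^{1/2}\w(X/\ep)$. By \eqref{norm},
\[
\|W_\ep\|^2+\beta_0\|W_\ep'\|^2\le1,\qquad\|V_\ep-W_\ep\|_{H^{-1/2}}\lesssim\ep .
\]
Along a subsequence, therefore,
\begin{equation}\label{limit}
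W_\ep\rightharpoonup W\text{ in }H^1,\qquad V_\ep\rightharpoonup W\text{ in }H^{-1/2},\qquad\int WQ=\int WQ'=0 .
\end{equation}

\begin{lem}\label{coer}
For $\ep$ small, $\ip{\LL\w}\w\gtrsim\|\w\|_c^2$ whenever $\ip\w\G=\ip\w\T=0$. Moreover $\ip\D\G\ne0$.
\end{lem}
\begin{proof}
Otherwise there is a sequence as in \eqref{seq} with $\limsup\ip{\LL\w}\w\le0$. Lemma \ref{KdV} gives $1+3\int QW^2\le0$. Hence $W\ne0$ and $\ip{\mathcal LW}W\le0$, against (K1). If $\ip\D\G=0$, the inequality applies to $\D$, and $\ip{\LL\D}\D=0$ by \eqref{ker}. Then $\D=0$, which contradicts $\LL\D=\G$.
\end{proof}

Decompose any $\w\in\X$ along $\T$, $\G$ and their orthogonal complement. Since $\LL\T=0$ and $\int\eta_c'\eta_{c_0}'\neq0$, we obtain
\begin{equation}\label{coer2}
\|\w\|_\X^2\lesssim_\ep\ip{\LL\w}\w+C_\ep\ip\w\G^2+\Big(\int w\eta_{c_0}'\Big)^2 .
\end{equation}

\subsection{Modulation and orbital stability}
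We fix the parameters by
\begin{equation}\label{orth}
\int\big(a(y,w)+\eta_cv\big)=0,\qquad\int w\,\eta_{c_0}'=0 .
\end{equation}
The first condition and \eqref{P} give
\begin{equation}\label{orth2}
P=P_c+\int wv,\qquad|\ip\w\G|\lesssim\|\mu w\|^2 .
\end{equation}

\begin{prop}\label{OS}
Under the hypotheses of Theorem \ref{MT}, there are $c,\rho\in C^1([0,T))$ satisfying \eqref{orth} and
\[
\E+|c-c_0|^2\lesssim_\ep\delta^2,\qquad|\rho'-c|\lesssim_\ep\E_\mu^{1/2}.
\]
\end{prop}
\begin{proof}
We have $\int\eta_cv=\int(\eta_cu+\eta_c'\Phi_c(y,\eta))$. Written in the variable $x$, the two expressions in \eqref{orth} are thus $C^1$ functions of $(c,\rho,\eta,u)\in\R^2\times L^\infty\times H^{-1}$. At the solitary wave their Jacobian in $(c,\rho)$ is diagonal, with nonzero entries $-\ip\D\G$ and $\|\eta_{c_0}'\|^2$. By \eqref{b1} and \eqref{b2}, $\E^{1/2}$ controls the distance to the wave in $L^\infty\times H^{-1}$. The implicit function theorem therefore gives $C^1$ parameters as long as $\E+|c-c_0|^2$ stays below a small constant depending on $\ep$. Since $s(p+p')\lesssim s(p)+s(p')$, this quantity is $O_\ep(\delta^2)$ at $t=0$.

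On such a time interval, apply Lemmas \ref{ell} and \ref{lin} to \eqref{H}, with $\omega=1$ and with $\E^{1/2}$ in place of $\delta$. We have $S\simeq s(p)$ by \eqref{SS}, and $S=\frac12s''(\eta_c')p^2+O(|p|^3)$. This gives $|\mathcal H|\lesssim\E$ and
\[
\mathcal H\ge\tfrac12\ip{\LL\w^\flat}{\w^\flat}+C^{-1}\mathcal R_1-C\E^{9/8}.
\]
By \eqref{orth}, \eqref{orth2} and Lemma \ref{lin}$(i)$, the last two terms of \eqref{coer2}, evaluated at $\w^\flat$, are $O_\ep(\E^{3/2})$. Hence $\E\lesssim_\ep\mathcal H$.

By \eqref{orth2}, Lemma \ref{lin}$(iii)$ and $\partial_cP_c\ne0$, we have $|c(t)-c(0)|\lesssim_\ep\E(t)+\E(0)$. The conservation of $H-c(0)P$ and the identity $d'=-P_c$ now give
\[
\mathcal H(t)-\mathcal H(0)=d(c(0))-d(c(t))-(c(t)-c(0))P=O_\ep\big(\E(t)^2+\E(0)^2\big).
\]
So $\E(t)\lesssim_\ep\delta^2$, and a continuity argument extends the decomposition to $[0,T)$.

Finally, differentiate the second condition in \eqref{orth}. By parity,
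\[
(\rho'-c)\int\eta_c'\eta_{c_0}'=\int(\rho'w-\theta-a)\eta_{c_0}'' .
\]
The bound on $\rho'-c$ follows from \eqref{b2}.
\end{proof}

\section{Virial estimates}\label{S3}

\subsection{Notation for the virial argument}
Define the symbols
\[
r(k)=\frac1{2(1+\beta k^2)}+\frac k{2\sinh2k},\qquad n(k)=\frac{\frac34-r(k)}{ik}.
\]
We also write $r$ and $n$ for the operators $r(D)$ and $n(D)$. Since $r(0)=\frac34$, both symbols are holomorphic in a strip, of orders $-2$ and $-1$. The kernels of $r$, $\partial_yr$ and $n$ are bounded and decay exponentially. A direct computation gives
\begin{equation}\label{symb}
\tfrac12\sech^2k+\big(\tfrac34-r\big)\mathsf t=\tfrac12\gamma\,\mathsf t,\qquad-\tfrac14+\tfrac34\beta k^2+r\,\mathsf p=\tfrac12\gamma\,\mathsf p,
\end{equation}
with the same factor
\[
\gamma(k)=\frac32-\frac1{1+\beta k^2}+\frac k{\sinh2k}\ge1 .
\]
It suffices to check the inequality for $\beta=\frac13$ and $x=2k\ge0$. It then reads $(1-\frac{x^2}{12})\sinh x\le x+\frac{x^3}{12}$. The two sides agree through order three, and all higher Taylor coefficients on the left are nonpositive.

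For $A_0\le A<\infty$ and a Lipschitz center $y_0(t)$, let
\[
\varphi=A\tanh\frac{y-y_0}A,\qquad\zeta=\sech\frac{y-y_0}A,\qquad\alpha=\rho'+y_0' .
\]
Thus $\varphi'=\zeta^2$, and $\alpha$ is the speed of the center in the original frame. The virial functional is the quadratic form
\[
\I=\int\varphi\,wv+\int\zeta^2w\,nv .
\]
By Lemma \ref{lin}$(iii)$ and \eqref{b2}, $|\I|\lesssim A\E$. From \eqref{sys} and $\partial_yn=\frac34-r$ we get
\begin{equation}\label{dI}
\frac{d\I}{dt}=\mathcal F+\mathcal M,\qquad\mathcal F=I_1+I_2+I_3+I_4 .
\end{equation}
Here, with $f=r(\zeta^2w)$,
\begin{align*}
I_1&=\int\varphi(w_y\B-v\theta_y)+\int\zeta^2\big(\tfrac14w\B+\tfrac34\theta v-\theta\,rv\big)+\int\big(f\B+(\zeta^2)'\theta\,nv\big),\\
I_2&=\int(w-\beta\,\partial_yS_p)\big(\varphi w_y+\tfrac14\zeta^2w+f\big),\\
I_3&=-\alpha\int\big(\zeta^2wv+(\zeta^2)'w\,nv\big),\\
I_4&=\int\big(\tfrac34\zeta^2a+\tfrac14\zeta^2wa_w-\varphi a_y\big)v+\int a_wfv\\
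&\qquad+\int a\big((\zeta^2)'nv-\zeta^2rv\big)+\int b\big(\varphi w_y+\tfrac14\zeta^2w+f\big),\\
\mathcal M&=\int\varphi(m_1v+m_2w)+\int\zeta^2(m_1\,nv+w\,nm_2).
\end{align*}
In $I_4$, two terms $\varphi a_ww_yv$ have cancelled.

Let $\mathsf m=|\rho'-c|+|c'|$. Then
\[
|m_1|+|\partial_ym_1|\lesssim_\ep\mathsf m\mu^4,\qquad|m_2|\lesssim_\ep\mathsf m\mu^4(1+|w_y|),\qquad|nm_2|\lesssim_\ep\mathsf m\mu^2 .
\]
Since $|\varphi|\le|\varphi(0)|+|y|$, estimates \eqref{b1} and \eqref{b2} give
\begin{equation}\label{M}
|\mathcal M|\lesssim_\ep(1+|\varphi(0)|)\big(|\rho'-c|+|c'|\big)\E_\mu^{1/2}.
\end{equation}

\subsection{The main estimate}
The flux $\mathcal F$ depends only on the state at one time and on $c,\alpha,y_0,A$. We write $\Err$ for any quantity such that
\[
|\Err|\lesssim(A^{-1}+\delta^{1/4})\E_\zeta+\ep^2\E_\mu^{1/2}\E_\zeta^{1/2}+\ep^2(1+|\varphi(0)|)\E_\mu .
\]

\begin{prop}\label{vir}
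For every regular state with $\E\le\delta^2$, $\delta$ small, and every $|\alpha|<1$,
\[
\mathcal F\ge\tfrac12\|\zeta\w^\flat\|_\alpha^2+\tfrac1{12}\mathcal R_\zeta+\Err .
\]
\end{prop}
\begin{proof}
By \eqref{b1} and \eqref{comm},
\begin{equation}\label{f}
|f|+|f_y|\lesssim\delta\zeta^2,\qquad\|\mu f\|_{H^1}\lesssim\|\mu w\| .
\end{equation}

\emph{Step 1. Control of $I_1$.} The last integral in $I_1$ is $\Err$, by \eqref{b2}, \eqref{b3} and \eqref{f}. So is $\int\varphi\eta_c'\B$, because $\ep|y|\mu\lesssim1$. The first identity in \eqref{Rel}, and \eqref{weak} with $F=\zeta^2\chi$, now give
\[
\int\varphi(w_y\B-v\theta_y)=\int_\Omega\zeta^2\Xi+\Err,\qquad\int\zeta^2\theta v=\int_\Omega\zeta^2|\nabla\chi|^2+\Err .
\]
The cubic term $\int\zeta^2w\B$ is not an error. Use the second identity in \eqref{Rel} with
\[
Z=\zeta^2\varrho(z)\max(z-\eta_c,\tilde w).
\]
In $\tilde\Omega$ we have $|\nabla Z|\lesssim\ell\zeta^2$. In $\mathcal C$ we have $Z_z=\zeta^2$ and $|Z_y|\lesssim(\delta+|\eta_c'|)\zeta^2$. Hence $\int\zeta^2w\B=\int_{\mathcal C}\zeta^2\Xi+\Err$, and
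\[
I_1=\int_{\tilde\Omega}\zeta^2\big(\Xi+\tfrac34|\nabla\chi|^2\big)-\int\zeta^2\theta\,rv+\int_{\mathcal C}\zeta^2\big(\tfrac54\Xi+\tfrac34|\nabla\chi|^2\big)+\Err .
\]
Since $|\Xi|\le\frac12|\nabla\chi|^2$, the last integrand is at least $\frac18\zeta^2|\nabla\chi|^2$.

Pull the first integral back to $\Omega_0$. As $|\tilde\eta|+|\tilde\eta_y|\lesssim\ell+\ep^2\mu$, Lemma \ref{ell} lets us replace $\zeta\nabla\chi$ by $\nabla\chi_0(\zeta v^\flat)$, and the Jacobian by $1$, up to $\Err$. Likewise, Lemmas \ref{ell} and \ref{lin}$(i)$ and \eqref{comm} let us replace $\zeta\theta$ by $\mathsf t(D)(\zeta v^\flat)$, and $\zeta\,rv$ by $r(\zeta v^\flat)$. By \eqref{chi0}, the flat forms $\int_{\Omega_0}\Xi$ and $\int_{\Omega_0}|\nabla\chi|^2$ have symbols $\frac12\sech^2k$ and $\mathsf t$. With \eqref{symb},
\begin{equation}\label{I1}
I_1\ge\frac12\int\gamma\,\mathsf t\,|\widehat{\zeta v^\flat}|^2+\frac18\int_{\mathcal C}\zeta^2|\nabla\chi|^2+\Err .
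\end{equation}

\emph{Step 2. Control of $I_2$.} Integrate by parts and use $S_pw_{yy}=\partial_yS-S_y$:
\begin{align*}
I_2={}&-\frac14\int\zeta^2w^2+\int(wf+\beta S_pf_y)+\beta\int\zeta^2\big(\tfrac54w_yS_p-S\big)\\
&+\beta\int\big(\tfrac14(\zeta^2)'wS_p-\varphi S_y\big).
\end{align*}
By \eqref{SS}, \eqref{f} and $|S_p|^2\lesssim s(w_y)$, the last integral is $\Err$, and $S$ may be replaced by $s$ in the others. Since $|s'(p)-p|\lesssim s(p)$, estimate \eqref{f} shows that the second integral equals $\int w\,(\mathsf pr)(D)(\zeta^2w)+\Err$. The symbol $\mathsf pr$ is bounded.

For $|p|\le\ell$ we have $\frac54ps'(p)-s(p)=\frac34p^2(1+O(\ell))$. For all $p$, convexity gives $\frac54ps'(p)-s(p)\ge\frac14s(p)$. By Lemma \ref{lin}$(i)$, \eqref{comm} and \eqref{symb},
\begin{equation}\label{I2}
I_2\ge\frac12\int\gamma\,\mathsf p\,|\widehat{\zeta w^\flat}|^2+\frac\beta4\int_{|w_y|>\ell}\zeta^2s(w_y)+\Err .
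\end{equation}

\emph{Step 3. Control of $I_3$ and $I_4$.} Lemma \ref{lin}$(iii)$ and \eqref{b2} give
\[
I_3=-\alpha\int\zeta^2w^\flat v^\flat+\Err .
\]
Each integral in $I_4$ is $O(\ep^2(1+|\varphi(0)|)\E_\mu)$. For the first, use \eqref{decay} and Lemma \ref{lin}$(iii)$ with $\omega=\mu$. For the second, use \eqref{f} and \eqref{b2} with $F=f\,\partial_z\Psi_c$. For the third, use $\|\mu\,nv\|+\|\mu\,rv\|\lesssim\|\mu v\|_{H^{-1}}$. For the fourth, use \eqref{ab} and \eqref{b1}.

We conclude by adding these bounds to \eqref{I1} and \eqref{I2}, since $\gamma\ge1$ and $\beta>\frac13$.
\end{proof}

\subsection{Consequences}

\begin{cor}\label{center}
For $\ep$ small there are $A_1(\ep)$ and $\delta_1(\ep)$ such that, if $y_0=0$, $|\alpha-c_0|\le\ep^3$, $A\ge A_1$ and $\E\le\delta^2\le\delta_1^2$, then
\[
\ep^2\E_\zeta\lesssim\|\zeta\w^\flat\|_\alpha^2+\mathcal R_\zeta\lesssim\mathcal F+C\ep^2\|\mu w\|^2,\qquad C=C(\beta).
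\]
\end{cor}
\begin{proof}
Call the middle quantity $\mathcal D$. The first inequality follows from \eqref{norm} and Lemma \ref{lin}$(ii)$. Young's inequality then gives $|\Err|\le\frac1{24}\mathcal D+C\ep^2\E_\mu$ for $A$ large and $\delta$ small. If $A\ge(\kappa\ep)^{-1}$, then $\mu/\zeta$ and its derivative are bounded by an absolute constant. Write $v^\flat=(v^\flat-\alpha w^\flat)+\alpha w^\flat$. By \eqref{norm} and Lemma \ref{lin},
\[
\E_\mu\lesssim\mathcal D+\|\mu w^\flat\|^2\lesssim\mathcal D+\|\mu w\|^2+\delta\E_\mu .
\]
For $\ep$ small, the resulting term $C\ep^2\mathcal D$ is absorbed in Proposition \ref{vir}.
\end{proof}

\begin{cor}\label{speed}
In Proposition \ref{OS}, $|c'|\lesssim_\ep\E_\mu$.
\end{cor}
\begin{proof}
Compute as in \eqref{dI}, with $\varphi=1$ and $\zeta=0$. By \eqref{orth2} and \eqref{Rel},
\[
c'\,\partial_cP_c=-\frac d{dt}\int wv=\int\big(\eta_c'\B+\beta S_y+a_yv-bw_y\big)-\int(m_1v+m_2w).
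\]
The bounds above show that the right side is $O_\ep(\E_\mu+(|\rho'-c|+|c'|)\E_\mu^{1/2})$. Proposition \ref{OS} completes the proof.
\end{proof}

\section{Absence of embedded eigenvalues}\label{S4}

In this section $c=c_0$, and functions may be complex valued.

\begin{prop}\label{eig}
Let $\ep$ be small. If $\w\in\X$, $\lambda\in\R$ and $\vartheta\in\mathbb C$ satisfy
\begin{equation}\label{eigeq}
i\lambda\w+\J\partial_y\LL\w=\vartheta\T,\qquad\ip\w\G=0,
\end{equation}
then $\w$ is a multiple of $\T$.
\end{prop}

If $\lambda\ne0$, the second condition follows from the first by pairing with $\G$. So the linearized operator has no nonzero imaginary eigenvalue in the energy space.

\begin{proof}
Suppose the claim fails along a sequence $\ep\to0$. Subtracting a multiple of $\T$ only changes $\vartheta$, so we may assume \eqref{seq}.

\emph{Step 1. Regularity and size of $\vartheta$.} If $v\in H^j$, the second component of \eqref{eigeq} gives $w\in H^{j+2}$. The first then gives $K[\eta_c]v\in H^{j+2}$. Hence $v\in H^{j+1}$, by elliptic regularity for the Dirichlet problem in $\Omega_{\eta_c}$. Thus $\w\in H^\infty$.

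Pairing \eqref{eigeq} with $\T$ gives $\vartheta\|\T\|^2=-\ip{\LL\w}{\J\T'}$. We have $\|\T\|^2\simeq\ep^5$, and $\|\J\T'\|_c\lesssim\ep^{9/2}$ by \eqref{decay}, \eqref{ab} and \eqref{norm}. Lemma \ref{KdV} yields
\begin{equation}\label{theta}
|\vartheta|\lesssim\ep^{-1/2}.
\end{equation}

\emph{Step 2. The limit in \eqref{limit} is not zero.} Let $\I(\cdot,\cdot)$ be the symmetric bilinear form of $\I$, with $y_0=0$. Let $\w_1\in H^\infty$ be real. Apply Corollary \ref{center} to $h\w_1$, with $\alpha=c$ and $\delta=\delta_1$. For small $h>0$ the slope of $hw_1$ is below $\ell$, so $(h\w_1)^\flat=h\w_1$. Dividing by $h^2$ and letting $h\to0$, we get
\[
\|\zeta\w_1\|_c^2\lesssim-2\I(\w_1,\J\partial_y\LL\w_1)+C\ep^2\|\mu w_1\|^2 .
\]
Add these inequalities for the real and imaginary parts of $\w$, and insert \eqref{eigeq}. The terms containing $\lambda$ cancel, by the symmetry of $\I$. From $|\varphi|\le|y|$, \eqref{decay} and \eqref{norm},
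\[
|\I(\w,\T)|\lesssim\ep^{3/2}\|\mu\w\|_\X\lesssim\ep^{3/2}(1+\|\mu w\|).
\]
Using \eqref{theta} and letting $A\to\infty$, we find
\[
1\lesssim\ep+\ep\|\mu w\|+\ep^2\|\mu w\|^2 .
\]
Hence $\|\sech(\kappa X)W_\ep\|=\ep\|\mu w\|\gtrsim1$, and $W\ne0$.

\emph{Step 3. The limit equation.} For $g\in C_c^\infty$, pair \eqref{eigeq} with $\ep^{-3/2}(g,g)(\ep y)$. We have
\[
\ep^{-2}(\mathsf p(\ep k)-c)\to\tfrac12+\beta k^2,\qquad\ep^{-2}(\mathsf t(\ep k)-c)\to\tfrac12-\tfrac13k^2,
\]
and both expressions are $O(1+k^2)$. Lemma \ref{KdV} and \eqref{limit} give
\[
i\lambda\ep^{-3}\int(W_\ep+V_\ep)g-\int W\,\mathcal Lg'=2\vartheta\ep^{1/2}\int Q'g+o(1).
\]
Choosing $g$ with $\int Wg\ne0$ shows that $\lambda\ep^{-3}$ is bounded. Along a subsequence we obtain $\Lambda\in\R$ and $\Theta\in\mathbb C$ with
\[
i\Lambda W+\partial_X\mathcal LW=\Theta Q' .
\]
If $\Lambda=0$, then $\mathcal LW=\Theta Q$. So $\ip{\mathcal LW}W=0$, and $W=0$ by (K1). If $\Lambda\ne0$, then (K2) gives $W=\Theta Q'/(i\Lambda)$, and $W=0$ by \eqref{limit}. Both cases contradict Step 2.
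\end{proof}

From now on $\ep$ is fixed, so small that all the preceding results hold. This determines $c_*$.

\section{Control of the localized error}\label{S5}

In this section $\LL$, $\T$, $\G$, $a_0$ and $b_0$ are taken at the speed $c_0$. We set $\zeta=\sech(y/A)$ with $A\ge A_1$, and $\mathcal Y=L^2\times H^{-1}$.

\subsection{A stationary estimate}

\begin{lem}\label{obs}
For every $\tau>0$ there is $A_2$ such that the following holds for $A\ge A_2$. Let $\lambda\in\R$, $\vartheta\in\mathbb C$, $\mathbf z\in\X$, and $\w\in\mathcal Y$ with $\int w\eta_{c_0}'=0$. Put $\mathbf F=i\lambda\w+\J\partial_y\LL\mathbf z-\vartheta\T$. Then
\[
\|\mu w\|+|\vartheta|\le\tau\|\zeta\mathbf z\|_\X+A\big(\|\zeta(\w-\mathbf z)\|_{\mathcal Y}+\|\zeta\mathbf F\|_{H^{-3}}+|\ip\w\G|\big).
\]
\end{lem}
\begin{proof}
Otherwise there are $A_j\to\infty$ and counterexamples with $\|\mu w_j\|+|\vartheta_j|=1$. Then $\|\zeta_j\mathbf z_j\|_\X\le\tau^{-1}$, and the three terms in the bracket tend to zero. Along a subsequence, $\zeta_j\mathbf z_j\rightharpoonup\w_\infty$ in $\X$ and $\vartheta_j\to\vartheta_\infty$. It follows that
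\[
\mu\mathbf z_j\rightharpoonup\mu\w_\infty\text{ in }\X,\qquad\mu\w_j\rightharpoonup\mu\w_\infty\text{ in }\mathcal Y,\qquad\mu w_j\to\mu w_\infty\text{ in }L^2 .
\]
Thus $\|\mu w_\infty\|+|\vartheta_\infty|=1$ and $\ip{\w_\infty}\G=\int w_\infty\eta_{c_0}'=0$. By Lemma \ref{ell}, $\mu\LL\mu^{-1}$ is bounded from $\X$ to its dual. So $\mu\LL\mathbf z_j\rightharpoonup\mu\LL\w_\infty$.

Pair the first component of $\mathbf F_j$ with $\eta_{c_0}'$. The term containing $\lambda_j$ vanishes, and in the limit
\[
\vartheta_\infty\|\eta_{c_0}'\|^2=-\int(\LL\w_\infty)_2\,\eta_{c_0}'' .
\]
Therefore $\w_\infty\ne0$. Testing $\mathbf F_j$ against a suitable function in $C_c^\infty$ now shows that $\lambda_j$ is bounded. In the limit, $\w_\infty$ solves \eqref{eigeq}. By Proposition \ref{eig} it is a multiple of $\T$, and $\int w_\infty\eta_{c_0}'=0$ forces it to vanish. This is a contradiction.
\end{proof}

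\subsection{Application to the solution}
Consider the solution of Proposition \ref{OS}. Multiplying $\delta$ by a constant depending on $\ep$, we may assume $\E+|c-c_0|^2\le\delta^2$ on $[0,T)$. Define $\w^\flat(t)$ with this $\delta$. It is bounded in $\X$, and weakly measurable in $t$ by its construction, hence measurable.

\begin{lem}\label{weaklin}
The function $\mathbf F=\partial_t\w+\J\partial_y\LL\w^\flat-(\rho'-c)\T$ satisfies
\[
\|\zeta\mathbf F\|_{H^{-3}}+\|\zeta(\w-\w^\flat)\|_{\mathcal Y}+|\ip\w\G|\lesssim_\ep\delta^{1/2}\E_\zeta^{1/2}.
\]
\end{lem}
\begin{proof}
Recall that $\E_\mu\le\E_\zeta$ and $|\rho'-c_0|\lesssim_\ep\delta$. Replacing $c$ by $c_0$ in any coefficient costs $O_\ep(\delta\E_\zeta^{1/2})$; for $K[\eta_c]$ this is Lemma \ref{ell}. The last two terms are then covered by Lemma \ref{lin}$(i)$ and \eqref{orth2}.

For $\mathbf F$ we go through \eqref{sys}. Lemma \ref{lin}$(i)$ handles $\theta$, and allows us to replace $\w$ by $\w^\flat$ in all linear terms. Each remaining term, multiplied by $\zeta$, is $O_\ep(\delta\E_\zeta^{1/2})$ in the space indicated:
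\begin{itemize}
\item $a-a_0w$ and $b-b_0w$ in $L^2$, by \eqref{b1};
\item $S_p-s''(\eta_c')w_y=O(s(w_y))$ in $L^1\subset H^{-1}$, by \eqref{b1};
\item $\B$ in $H^{-2}$, by \eqref{b3} and $H^2\subset W^{1,\infty}$;
\item $(a_w(y,w)-a_w(y,0))v$ in $H^{-2}$, by Lemma \ref{lin}$(iii)$ with $\omega=\mu$;
\item $(m_1,m_2)-(\rho'-c)\T$ in $H^{-1}$, by Proposition \ref{OS} and Corollary \ref{speed}.
\end{itemize}
In \eqref{sys} the second item carries two derivatives, and the others at most one.
\end{proof}

\begin{prop}\label{loc}
For $\tau>0$, $A\ge\max(A_1,A_2(\tau))$ and $T_1<T$,
\[
\int_0^{T_1}\big(\|\mu w\|^2+|\rho'-c|^2\big)dt\lesssim_\ep(\tau^2+A^2\delta)\int_0^{T_1}\E_\zeta\,dt+A^2\delta^2 .
\]
\end{prop}
\begin{proof}
Let $h(t)=\max(0,\min(1,t,T_1-t))$. On the whole time axis,
\[
\partial_t(h\w)+\J\partial_y\LL(h\w^\flat)-h(\rho'-c)\T=h\mathbf F+h'\w .
\]
Take the Fourier transform in $t$. The second condition in \eqref{orth} is linear and independent of time, so Lemma \ref{obs} applies at each frequency. Square, integrate, and use Plancherel's theorem together with Lemmas \ref{weaklin} and \ref{lin}$(ii)$. The term $h'\w$, and the times at which $h\ne1$, contribute $O_\ep(A^2\delta^2)$.
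\end{proof}

\section{Proof of the Main Theorem}\label{S6}

Part $(i)$ is Proposition \ref{OS}.

\subsection{Closing the virial estimate}
Take $y_0=0$, so that $\alpha=\rho'$. Integrate \eqref{dI} and use Corollary \ref{center}. Bound $\mathcal M$ by \eqref{M}, Corollary \ref{speed} and Young's inequality. We get
\[
\int_0^{T_1}\E_\zeta\,dt\lesssim_\ep A\delta^2+\int_0^{T_1}\big(\|\mu w\|^2+|\rho'-c|^2\big)dt .
\]
The constants here and in Proposition \ref{loc} do not depend on $\tau$, $A$ or $T_1$. Choose first $\tau$ small, then $A$, and then $\delta_0$ with $A^2\delta_0$ small. The integral of $\E_\zeta$, which is finite, can then be absorbed. Let $T_1\to T$. By Proposition \ref{OS} and Corollary \ref{speed},
\begin{equation}\label{final}
\int_0^T\big(\E_\mu+|\rho'-c|^2+|c'|\big)dt\lesssim_\ep\delta^2 .
\end{equation}

\subsection{Decay along subsonic paths}
Let $\sigma_1=\frac12(1+\sigma)$, and let $x_*$ be Lipschitz with $|x_*'|\le\sigma_1$. Take $y_0=x_*-\rho$, so that $\alpha=x_*'$. By \eqref{norm} and Lemma \ref{lin}$(ii)$, the main terms in Proposition \ref{vir} are $\gtrsim(1-\sigma_1^2)\E_\zeta$. Fix a new $A$, large in terms of $\sigma$, and decrease $\delta_0$. Since $|\varphi(0)|\le A$, Proposition \ref{vir} and \eqref{M} give
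\[
\frac{d\I}{dt}\ge C^{-1}\E_\zeta-C\,\E_\mu,\qquad C=C(\beta,c_0,\sigma).
\]
By \eqref{final},
\begin{equation}\label{path}
\int_0^T\E_\zeta\,dt\le C\delta^2,
\end{equation}
uniformly in the path. As $e(t,x_*(t))\lesssim\E_\zeta$, part $(ii)$ follows.

\subsection{Convergence}
Let $T=\infty$. By \eqref{final}, $c(t)$ has a limit $c_+$. We first prove \eqref{AS}.

Let $t_j\to\infty$ and $|x_j|\le\sigma t_j$. Since $\sigma<\sigma_1$, after passing to a sparse subsequence there is a path with $|x_*'|\le\sigma_1$ and $x_*=x_j$ on $[t_j,t_j+1]$. Put
\[
\mathbf U_j(t,x)=(\eta,u)(t,x+x_j)-(\eta_{c(t)},u_{c(t)})(x+x_j-\rho(t)).
\]
Fix $\mathbf g\in C_c^\infty$, and note that $u-u_c=v+\partial_y[\Phi_c(y,\eta)-\Phi_c(y,\eta_c)]$. By \eqref{b2} and \eqref{path},
\[
\int_{t_j}^{t_j+1}|\ip{\mathbf U_j}{\mathbf g}|^2dt\to0 .
\]
The functions $\ip{\mathbf U_j}{\mathbf g}$ are uniformly Lipschitz in time. Indeed, $c'$ and $\rho'$ are bounded, and $|s'|\le1$. The terms $K[\eta]u$ and $\B[\eta,u]$ in \eqref{WW} are bounded as distributions by the energy, exactly as in \eqref{b2} and \eqref{b3}. Hence $\mathbf U_j(t_j)\to0$ in distributions.

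This sequence is bounded in $W^{1,1}_{\rm loc}\times H^{-1}$, which embeds compactly in $(L^q\times H^{-2})(-1,1)$. So it tends to zero in the latter space. Since $c(t)\to c_+$, we obtain \eqref{AS}.

It remains to consider $\rho'$. The parameter fixed by \eqref{orth} satisfies $\rho'-c\in L^2\cap L^\infty$, and we smooth it to obtain a pointwise limit. Set
\[
\bar\rho(t)=\rho(t)+\int_0^1(1-\tau)(\rho'-c)(t+\tau)\,d\tau,\qquad\text{so that}\qquad\bar\rho'(t)-c(t)=\int_t^{t+1}(\rho'-c).
\]
By \eqref{final}, both $\bar\rho-\rho$ and $\bar\rho'-c$ tend to zero, and they are $O_\ep(\delta)$ in $L^2\cap L^\infty$. When $\rho$ is replaced by $\bar\rho$, the new values of $\E$ and $e$ are at most a constant times the old ones, plus $O_\ep(|\bar\rho-\rho|^2)$. Thus $(i)$, $(ii)$ and \eqref{AS} persist for $(c,\bar\rho)$, and $\bar\rho'\to c_+$. Theorem \ref{MT} is proved. \qed

\appendix

\section{Proof of Lemma \ref{sol}}\label{AppA}

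The existence of these waves is classical \cite{AK,Sac}. We include a construction because we need the harmonic extension. Here $\ep^2=1-c^2$.

Parametrize the fluid conformally by $\xi\mapsto\xi+h(\xi)$, $-1<\operatorname{Im}\xi<0$, with surface elevation $Y=\operatorname{Im}h|_\R$. Given an even $Y$, define $h$ by
\[
h'(\xi)=\Big(\frac D{\sinh D}Y\Big)(\xi+i),\qquad h(-i)=0 .
\]
Then $h$ is real on the bottom, and $h'=NY+iY'$ on $\R$, where $N=D\coth D$. Set $(\Phi_c+i\Psi_c)(\xi+h(\xi))=c\,h(\xi)$. The first two conditions in \eqref{steady} hold automatically. With $\mathsf J^2=(1+NY)^2+Y'^2$, the third becomes
\[
Y+\frac{c^2}2(\mathsf J^{-2}-1)-\beta\,\mathsf J^{-3}\big((1+NY)Y''-Y'NY'\big)=0 .
\]
Its linear part has symbol $m(k)=1+\beta k^2-c^2k\coth k\ge\ep^2+\beta_0k^2$. With $Y(\xi)=\ep^2q(\ep\xi)$, the equation reads
\begin{equation}\label{fix}
q+\mathsf M_\ep(D)\big(\tfrac32q^2+\ep^2R_\ep(q)\big)=0,\qquad\mathsf M_\ep(k)=\frac{\ep^2}{m(\ep k)} .
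\end{equation}

For a small $\kappa_1(\beta)>0$, let $\mathcal A^j$ be the space of even functions, real on $\R$ and holomorphic in $|\operatorname{Im}X|<\kappa_1$, with norm
\[
\sup_{|\tau|<\kappa_1}\|\cosh(\kappa_1\cdot)\,q(\cdot+i\tau)\|_{H^j}.
\]
It is an algebra for $j\ge1$, and $\mathcal A^1\cdot\mathcal A^0\subset\mathcal A^0$. In the strip $|\operatorname{Im}k|\le\kappa_1$ we have
\[
|\ep k\coth\ep k-1|\lesssim\min(\ep|k|,\ep^2|k|^2),\qquad|\partial_k\mathsf M_\ep^{-1}|\lesssim|k| .
\]
By the first bound, $R_\ep:\mathcal A^2\to\mathcal A^0$ is analytic and bounded on any fixed ball, uniformly for small $\ep$. By the second, $|\mathsf M_\ep|\lesssim(1+|k|^2)^{-1}$ in the strip. Thus $\mathsf M_\ep\to\mathsf M_0=(1+\beta_0k^2)^{-1}$ uniformly there.

At $\ep=0$, equation \eqref{fix} is solved by $Q$. The linearization $1+3\mathsf M_0(D)Q$ is a compact perturbation of the identity on $\mathcal A^2$. It is injective, because $\ker\mathcal L$ is spanned by the odd function $Q'$. The implicit function theorem gives solutions $q_\ep\to Q$ in $\mathcal A^2$, smooth in $\ep>0$.

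In $|\operatorname{Im}\xi|\le\kappa_1/(2\ep)$ we now have $|h'|\lesssim\ep^2e^{-\kappa_1\ep|\operatorname{Re}\xi|}$ and $|h|\lesssim\ep$. So $\xi+h$ is injective there, and its image contains the strip of half that width. Cauchy's estimates, integration in $z$ from the bottom, and the relation $\eta_c(\xi+\operatorname{Re}h(\xi))=Y(\xi)$ give all the claims with $\kappa=\kappa_1/5$. The spare decay absorbs the powers of $y$ produced by $\partial_c$. \qed

\section{Proof of Lemma \ref{ident}}\label{AppB}

\subsection{The equations}
We have $K[\eta]u=\theta+\Psi_c(y,\eta)=\theta+a+c\eta_c$. This gives the first equation in \eqref{sys}.

Let $(U,V)$ and $(U_1,V_1)$ be the velocities of $\Psi_c$ and $\chi$ at $z=\eta$. Then $U=a_w$ and $v=U_1+\eta_yV_1$. At fixed $x$, $\partial_t\eta=V+V_1-\eta_y(U+U_1)$. Expanding,
\begin{align*}
\B[\eta,u]&=\B+Uv+\tfrac12(U^2+V^2)-V\partial_t\eta,\\
\partial_t[\Phi_c(x-\rho,\eta)]&=-\rho'U+V\partial_t\eta+c'\partial_c\Phi_c .
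\end{align*}
The sum of these two lines is $\B+a_wv+\Pi_c(y,\eta)-(\rho'-c)a_w+c'\partial_c\Phi_c$. Insert this in \eqref{WW} and subtract the last identity of \eqref{steady}. This gives the second equation.

\subsection{Momentum and energy}
Green's formula for $\Psi_c$ and $z+1$ gives
\[
\int(\eta+1)\,\partial_y[\Phi_c(y,\eta)]=\int\Psi_c(y,\eta).
\]
Since $\int\partial_y[\Phi_c(y,\eta)]$ does not depend on $\eta$, we get \eqref{P}. By \eqref{weak}, the kinetic energy equals
\[
\frac12\int_\Omega|\nabla\chi|^2+\int(a+c\eta_c)v+\frac12\int_\Omega|\nabla\Psi_c|^2 .
\]
The last term, minus $c\int a$, equals its value at $w=0$ plus $\int\!\int_{\eta_c}^\eta\Pi_c\,dz\,dy$. The terms of $H-cP$ that are linear in $w$ cancel by \eqref{steady}, and \eqref{H} follows.

\subsection{The Rellich identities}
Since $\chi$ is harmonic, the fields $(\Xi,-\chi_y\chi_z)$ and $(\chi_y\chi_z,\Xi)$ are divergence free. Multiply them by $\varphi$ and $Z$ respectively, and integrate over $\Omega$. The bottom does not contribute, because $\chi_y=Z=0$ there. On the surface, $v=\chi_z-\eta_y\chi_y$ and $\theta_y=\chi_y+\eta_y\chi_z$. Hence the two normal fluxes are
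\[
-\eta_y\Xi-\chi_y\chi_z=\eta_y\B-v\theta_y\qquad\text{and}\qquad\Xi-\eta_y\chi_y\chi_z=\B .
\]
This proves \eqref{Rel}. \qed

\end{document}
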